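# Friedman's Problem 41 has continuum many solutions, and admissibility in Kreisel–Putnam logic is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Prucnal showed that Medvedev's logic is structurally complete and has the disjunction property. We construct continuum many other intermediate logics with both properties, so the solution to Friedman's Problem 41 is not unique. The same holds for his Problem 42. We also show that no intermediate logic with both properties is recursively enumerable, and that the decidable logic KP has an undecidable admissibility problem.

## 1. Introduction

A rule $\alpha/\beta$ is *admissible* in an intermediate logic $L$ if $\sigma\alpha\in L$ implies $\sigma\beta\in L$ for every substitution $\sigma$. Call $L$ a *Friedman logic* if

- $\alpha\vee\beta\in L$ iff $\alpha\in L$ or $\beta\in L$ (the disjunction property), and
- $\alpha\to\beta\in L$ iff $\alpha/\beta$ is admissible (structural completeness).

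Friedman's Problem 41 [5] concerns the existence and uniqueness of a set of formulas obeying these conditions and the evident ones for $\wedge$ and $\bot$. See [15] for an account.

The logic KP is axiomatized over intuitionistic logic by the scheme
$$\Big(\neg\alpha\to\bigvee_l\beta_l\Big)\to\bigvee_l(\neg\alpha\to\beta_l).$$
The logic ND restricts this scheme to negated $\beta_l$.

**Previous results.** Prucnal [12] proved that Medvedev's logic ML is a Friedman logic. By results of Prucnal, Levin and Maksimova, every Friedman logic $L$ satisfies $\mathrm{KP}\subseteq L\subseteq\mathrm{ML}$ [8, 11, 12, 15]. To my knowledge, uniqueness has remained open. Almeida and Knudstorp [1], and independently Pawlowski [9], recently proved that ML is undecidable.

All logics between ND and ML have inquisitive logic as their negative variant [3]. Iemhoff and Yang [7] proved this variant structurally complete for flat substitutions, and asked about admissibility in ND and KP themselves. Admissibility is decidable for intuitionistic logic and many of its extensions [13]. It is undecidable for some decidable modal logics [2, 16], now including K [10]. I know of no earlier example among decidable intermediate logics.

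**New results.**

**Theorem A.** There are Friedman logics $L_I$ ($I\subseteq\mathbb N$) and formulas $\delta_e$ ($e\in\mathbb N$) such that $L_\varnothing=\mathrm{ML}$, and $\delta_e\in L_I$ iff $e\notin I$. Hence there are exactly $2^{\aleph_0}$ Friedman logics.

**Theorem B.** Admissibility is $\Pi^0_1$-hard in ND, in KP, and in every Friedman logic. In particular, no Friedman logic is recursively enumerable.

Since KP is decidable [6], its admissibility problem is $\Pi^0_1$-complete. Section 8 transfers Theorem A to Problem 42.

**Idea of Theorem A.** We build formulas each of whose refutations must contain a coded refutation of the next formula. This forces an infinite tower of codes, as in self-simulating tilings [4]. A "guarded" version of the coding accepts arbitrary input, so the tower can be cut off at any level and turned into a substitution. The main point is that passing two levels lowers implication depth. A given true formula therefore survives any sufficiently deep cut, and this yields structural completeness.

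## 2. Models and products

A *polynomial* is a formula built from variables, $\bot,\top,\wedge,\vee$. The *depth* of a formula is its nesting depth of $\to$, where $\neg\alpha$ means $\alpha\to\bot$.

A *model* is a poset with a least element $0$, together with a nonempty downset for each variable. Unspecified variables are true everywhere. The formula $\bot$ holds only at $0$, and $x\Vdash\alpha\to\beta$ iff every $y\le x$ satisfying $\alpha$ satisfies $\beta$. Every formula holds at $0$. Deleting $0$ and reversing the order gives an ordinary Kripke model.

In a *team model*, the poset is a field of subsets of a set $X$ that contains all singletons. Its elements are *teams*, and the elements of $X$ are *vertices*. We say that the model is *on* $X$. ML is the logic of the finite team models.

A class of team models is *closed* if each member has the following properties.

- **(C1)** For each formula $\chi$, the union of the teams satisfying $\chi$ is a team.
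- **(C2)** Let $Y$ be a team. For finitely many variables $p$, let $t_p$ be a finite team disjoint from $Y$ that satisfies a formula $\chi_p$. Then the class contains the model on $Y$ in which $p$ has value $\{Z\subseteq Y:t_p\cup Z\Vdash\chi_p\}$.

### Products

In a product $N_1\times\dots\times N_r$, put $\chi^{(i)}=\{x:x_i\Vdash\chi\}$. A set is *decomposable* if it is built from such sets by finite intersections and nonempty finite unions. The maps $\chi\mapsto\chi^{(i)}$ preserve $\wedge$ and $\vee$, and $\bot=\bigcap_i\bot^{(i)}$. For $I\neq\varnothing$,
$$\bigcap_i\alpha_i^{(i)}\to\bigcup_{i\in I}\beta_i^{(i)}\;=\;\bigcup_{i\in I}(\alpha_i\to\beta_i)^{(i)}.\tag{1}$$
Indeed, a counterexample to the left side can be chosen coordinatewise, using $0$ outside $I$.

Thus, if the variables have decomposable values, so does every formula. An expression for its value is computable from the expressions for the variables and *does not depend on the factors*. This is a Feferman–Vaught argument. A product of team models is a team model on the disjoint union.

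For finite $K$, regard $\mathcal P(K)$ as a product of one-vertex factors. Let $\mathbf F$ denote the empty set of points, which differs from $\bot=\{0\}$. A decomposable valuation on $\mathcal P(K)\times N$ can be given by *sections*:
$$(w,z)\Vdash p\iff z\Vdash p_w.$$
Here each $p_w$ is a formula or $\mathbf F$, the $p_w$ decrease as $w$ grows, and $p_\varnothing\ne\mathbf F$. Sections commute with $\wedge$ and $\vee$, and
$$\bot_\varnothing=\bot,\qquad \bot_w=\mathbf F\ \ (w\ne\varnothing),\qquad(\alpha\to\beta)_w=\bigwedge_{v\subseteq w}(\alpha_v\to\beta_v).\tag{2}$$
We simplify using $\mathbf F\to\beta=\top$ and, for a formula $\alpha$, $\alpha\to\mathbf F=\mathbf F$.

The next lemma extends the substitution used by Levin and Skvortsov (see [11]).

**Lemma 1.** Fix expressions defining a decomposable valuation on
$$B(N_1,\dots,N_r)=\mathcal P(K)\times N_1\times\dots\times N_r,\qquad |K|+r>0.$$
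There is a substitution $\sigma$ with the following properties.

(a) If $\chi$ holds in $B(N_1,\dots,N_r)$ for all team models $N_i$, then $\sigma\chi$ holds in every team model satisfying (C1).

(b) If $\chi$ fails in $B(N_1,\dots,N_r)$ for certain team models $N_i$, then $\sigma\chi$ fails under some decomposable valuation on the same product.

If $r=0$, the values of $\sigma$ are built from negated formulas.

*Proof.* For $j\in K\sqcup\{1,\dots,r\}$ choose negated formulas $\zeta_j$ in fresh variables that are classically consistent, pairwise exclusive and jointly exhaustive. Obtain $\sigma p$ from the expression for $p$ by replacing $\bot^{(y)}$ with $\neg\zeta_y$ for $y\in K$, and $\alpha^{(i)}$ with $\zeta_i\to\alpha$.

A team satisfies a negation iff all its singletons do. So in a model satisfying (C1), the vertices are partitioned into teams $X_j$, and $\zeta_j$ holds exactly at the subteams of $X_j$. Let $N_i$ be the restriction to $X_i$, and put
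$$\pi(Z)=\big(\{y\in K:Z\cap X_y\neq\varnothing\},\,Z\cap X_1,\dots,Z\cap X_r\big).$$
This map sends the subteams of $Z$ onto the points below $\pi(Z)$, and sends only $\varnothing$ to $0$. Also $Z\Vdash\sigma p$ iff $\pi(Z)\Vdash p$. By induction the same equivalence holds for all formulas, which proves (a).

For (b), give each old variable $p$ the value $\bigcap_i p^{(i)}$. Assign to factor $j$ a classical valuation satisfying $\zeta_j$. Let a fresh variable hold at a team iff the team misses every factor whose valuation makes that variable false. Then $\pi$ is the identity. ∎

## 3. Coding first-order sentences

A *specification* has sorts $1,\dots,k$ and finitely many symbols $R$, each with a nonempty set $J_R$ of sorts. It has finitely many axioms $(i,\beta)$, where $i$ is a sort and $\beta$ is a Boolean combination of symbols.

A structure for it consists of disjoint nonempty sets $A_1,\dots,A_k$ and, for each $R$, a family of sets with exactly one element from each $A_i$, $i\in J_R$, and no other elements. A *transversal* has exactly one element from every $A_i$. It satisfies $R$ if its restriction to $J_R$ belongs to $R$. The axiom $(i,\beta)$ says that every transversal agrees, outside sort $i$, with one satisfying $\beta$.

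**Lemma 2.** From a relational first-order sentence $\Theta$ one can compute a specification, with $k\geq4$ and with each ternary symbol of $\Theta$ on sorts $1,2,3$, such that:

(a) Every model $\mathfrak A$ of $\Theta$ gives a model of the specification with $A_i=\mathfrak A\times\{i\}$ and the same ternary relations.

(b) Every model of the specification gives a model $\mathfrak A$ of $\Theta$ and surjections $A_i\to\mathfrak A$, under which these ternary relations are the preimages of those of $\mathfrak A$.

*Proof.* Use equality to remove repeated variables from atoms. Pass to prenex form and name its successive subformulas by new relation symbols, with a dummy argument to avoid arity zero. Up to expansion, this replaces $\Theta$ by finitely many sentences $\forall\bar v\,\exists v_i\,\theta$ with $\theta$ quantifier-free.

Take $k$ larger by $4$ than all arities and variable indices. Use symbols $E_{ij}=E_{ji}$ for $i\ne j$, and $R_{\bar\imath}$ for each relation symbol $R$ and each tuple $\bar\imath$ of distinct sorts. A universal condition that omits some sort is an axiom of the permitted form. So we may require:

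- every element of sort $i$ has an $E_{ij}$-neighbour;
- $E_{ij}\wedge E_{jl}\to E_{il}$ for distinct $i,j,l$;
- $E_{ij}\to(R_{\bar\imath}\leftrightarrow R_{\bar\imath[j/i]})$ when $i$ occurs in $\bar\imath$ and $j$ does not;
- the axioms $(i,\theta)$, reading $v_i=v_j$ as $E_{ij}$ and $R(v_{\bar\imath})$ as $R_{\bar\imath}$.

Part (a) is clear. For (b), consider the graph formed by the $E_{ij}$. Two vertices of sort $i$ with a common neighbour of sort $j$ have the same neighbours in every third sort. Using one of those neighbours, we see that they also have the same neighbours in sort $j$. So shortest paths have length at most two, and connected vertices of different sorts are adjacent.

Let $\mathfrak A$ be the set of components. Each meets every sort. Two tuples, each with distinct sorts, that represent the same tuple of components can be transformed into each other by repeatedly moving one entry to a neighbour of an unused sort. So the $R_{\bar\imath}$ induce a single relation on $\mathfrak A$. The last group of axioms gives $\mathfrak A\models\Theta$. ∎

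Take propositional variables $s_i,\mu_i,r_R$. Put $n_i=\neg s_i$ and $\nu=\bigvee_i n_i$. Translate Boolean combinations by
$$R^*=\Big(\bigwedge_{i\notin J_R}n_i\Big)\to r_R,\qquad(\beta\wedge\gamma)^*=\beta^*\wedge\gamma^*,\qquad(\neg\beta)^*=\beta^*\to\nu.$$
Define
$$\varphi_\Theta=\bigwedge_{i\ne j}\neg(s_i\wedge s_j)\wedge\bigwedge_{(i,\beta)}\big((\beta^*\to\nu)\to\mu_i\vee\nu\big),\qquad\psi_\Theta=\bigvee_i(s_i\to\mu_i).$$

Suppose that the vertices in $A_i$ satisfy $s_i$ and no other $s_j$, and that membership in $R$ is given by truth of $r_R$. A transversal $t$ refutes $\nu$, while all its proper subteams satisfy $\nu$. Hence
$$t\Vdash\beta^*\iff t\text{ satisfies }\beta.\tag{3}$$

**Lemma 3.** (a) Let $C=\bigsqcup_iA_i$ be a finite model of the specification, and let $N$ be any model. On $\mathcal P(C)\times N$, let $(w,z)$ satisfy

- $s_i$ iff $w\subseteq A_i$ and $z=0$;
- $\mu_i$ iff $A_i\not\subseteq w$;
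- $r_R$ iff $w$ is empty or contained in a member of $R$.

Then $n_i$ holds iff $w\cap A_i=\varnothing$, the formula $\varphi_\Theta$ holds everywhere, and $\psi_\Theta$ fails iff $w=C$.

(b) If a team satisfies $\varphi_\Theta$ but not $\psi_\Theta$, it has subteams $A_i\Vdash s_i$ that form a model of the specification, with $R$ given by $r_R$.

*Proof.* (a) If $(w,z)$ refutes $\mu_i\vee\nu$, then $w$ contains $A_i$ and a transversal. For each axiom $(i,\beta)$ it therefore contains a transversal satisfying $\beta$. By (3), $(w,z)$ refutes $\beta^*\to\nu$. The other claims are immediate.

(b) Choose subteams $A_i$ satisfying $s_i$ and refuting $\mu_i$. They are nonempty and disjoint. For an axiom $(i,\beta)$ and a transversal $t$, the team $t\cup A_i$ refutes $\mu_i\vee\nu$. So some subteam of it satisfies $\beta^*$ and refutes $\nu$. That subteam contains the required transversal. ∎

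### Proof of Theorem B

Call $L$ *product-closed* if, whenever $N_1$ and $N_2$ satisfy all theorems of $L$, so does $N_1\times N_2$ under the valuation $p\mapsto p^{(1)}\cap p^{(2)}$.

**Lemma 4.** ND, KP and all Friedman logics are product-closed.

*Proof.* In this product, $\neg\alpha=(\neg\alpha)^{(1)}\cap(\neg\alpha)^{(2)}$. For KP and ND, suppose $x$ refutes each $\neg\alpha\to\beta_l$. Write $\beta_l$ as an intersection of sets $\bigcup_{i\in I}\gamma_i^{(i)}$. In the case of ND, the $\gamma_i$ can be taken to be negations. By (1), for each $l$ one of these sets, say $\bigcup_{i\in I_l}\gamma_{l,i}^{(i)}$, has $x_i\nVdash\neg\alpha\to\gamma_{l,i}$ for all $i\in I_l$.

The axiom in $N_i$ gives $y_i\le x_i$ satisfying $\neg\alpha$ and refuting all these $\gamma_{l,i}$. If there are none, take $y_i=0$. The point $(y_1,y_2)$ shows that $x$ refutes $\neg\alpha\to\bigvee_l\beta_l$.

Now let $L$ be a Friedman logic. Read $\alpha^{(1)}$ as $\neg\zeta\to\alpha$ and $\alpha^{(2)}$ as $\neg\neg\zeta\to\alpha$. We claim that $L$ proves the product identities of Section 2. Preservation of $\vee$ is the KP axiom. The only other part that is not intuitionistically valid is the left-to-right implication in (1) for $I=\{1,2\}$.

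By structural completeness, it suffices to show that the right side is in $L$ whenever the left side is, for arbitrary $\zeta,\alpha_i,\beta_i$. Suppose the right side is not in $L$. Structural completeness gives substitutions $\sigma_1,\sigma_2$ with
$$\sigma_1(\neg\zeta\wedge\alpha_1),\ \sigma_2(\neg\neg\zeta\wedge\alpha_2)\in L,\qquad\sigma_1\beta_1,\ \sigma_2\beta_2\notin L.$$
For a fresh variable $v$, put $\sigma p=(\neg v\to\sigma_1p)\wedge(\neg\neg v\to\sigma_2p)$. Under $\neg v$ this agrees with $\sigma_1$, and under $\neg\neg v$ with $\sigma_2$. So $L$ proves $\neg\sigma\zeta\leftrightarrow\neg v$ and both formulas $\sigma(\alpha_i^{(i)})$. If the left side were in $L$, we would get
$$(\neg v\to\sigma_1\beta_1)\vee(\neg\neg v\to\sigma_2\beta_2)\in L.$$
The disjunction property and substitution of a constant for $v$ give a contradiction. This proves the claim.

Let $\chi\in L$, let $\zeta$ be a fresh variable, and substitute $p^{(1)}\wedge p^{(2)}$ for each $p$. By the claim, the result is $L$-equivalent to a conjunction of disjunctions of formulas $\gamma^{(i)}$, with $\gamma$ free of $\zeta$. The same expression defines $\chi$ in $N_1\times N_2$. Each conjunct has a disjunct $\gamma^{(i)}\in L$, and then $\gamma\in L$. Hence $\chi$ holds in the product. ∎

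**Proposition 5.** Let $L$ be product-closed, with $\mathrm{ND}\subseteq L\subseteq\mathrm{ML}$. Then $\Theta$ has a finite model iff $\varphi_\Theta/\psi_\Theta$ is not admissible in $L$.

*Proof.* Suppose $\Theta$ has a finite model. Lemmas 2(a), 3(a) and 1, with $r=0$, give $\sigma$ such that $\sigma\varphi_\Theta\in\mathrm{ML}$ and $\sigma\psi_\Theta\notin\mathrm{ML}$. Every formula built from negated formulas is ND-equivalent to a disjunction of negations [11]. By the disjunction property and Glivenko's theorem, such a formula belongs to ND if it belongs to ML. Thus $\sigma\varphi_\Theta\in L$ and $\sigma\psi_\Theta\notin L$.

Conversely, suppose $\sigma\varphi_\Theta\in L$ and $\sigma\psi_\Theta\notin L$. Work with the finitely many variables of these formulas. Let $N$ be the canonical model of $L$, with the inconsistent theory as $0$. Every nonzero point lies above an atom, that is, a maximal consistent theory.

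Choose $z_i$ satisfying $\sigma s_i$ and refuting $\sigma\mu_i$. Let $A_i$ be the finite nonempty set of classical valuations of the atoms below $z_i$. Evaluate formulas on sets of classical valuations by letting a variable hold iff all members make it true. This finite team model satisfies $\sigma\varphi_\Theta$, so the members of $A_i$ satisfy $\sigma s_i$ and no other $\sigma s_j$. Interpret $R$ by $\sigma r_R$.

Consider an axiom $(i,\beta)$, and let $t$ be a transversal with its element of sort $i$ removed. By product-closure, $\mathcal P(t)\times N$ satisfies $\sigma\varphi_\Theta$. The point $(t,z_i)$ refutes $\sigma(\mu_i\vee\nu)$. So some $(t',z')\le(t,z_i)$ satisfies $\sigma\beta^*$ and refutes $\sigma\nu$. This forces $t'=t$ and $z'\ne0$.

Take an atom $b\le z'$, with valuation $a\in A_i$. The model below $(t,b)$ is isomorphic to $\mathcal P(t\cup\{a\})$. By (3), the transversal $t\cup\{a\}$ satisfies $\beta$. So the specification has a finite model, and by Lemma 2(b) so does $\Theta$. ∎

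Finite satisfiability is $\Sigma^0_1$-complete by Trakhtenbrot's theorem [14]. Lemma 4 and Proposition 5 therefore prove Theorem B.

## 4. Systems and diagrams

A *clause* is a formula
$$[a,b,c]:=\big(a\wedge(b\to c)\big)\to c,$$
where $a,b,c$ are polynomials. We write $a\le c$ for $[a,\bot,c]$. An equation abbreviates two such clauses.

A point $x$ is *correct* for $[a,b,c]$ if, whenever $x$ satisfies $a$ and refutes $c$, some *witness* $y\le x$ satisfies $b$ and refutes $c$. The clause holds at $x$ iff every $y\le x$ is correct for it.

A *system* $\Sigma$ is a finite set of clauses together with a polynomial $\psi$, its *goal*. A *refutation* of $\Sigma$ is a team model whose greatest team satisfies the clauses but not the goal.

A *diagram* is a finite set with ternary relations $R_\tau$ for $\tau\in\{=,\wedge,\vee,\to,*\}$, where $R_=$ is the diagonal and $R_*$ consists of one triple. A *realization* on $Y$ is a team model on $Y$ with a variable, of value $h(a)$, for each element $a$, such that:

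| For $(a,b,c)$ in | Requirement |
|---|---|
| $R_\wedge$ | $h(c)=h(a)\cap h(b)$ |
| $R_\vee$ | $h(c)=h(a)\cup h(b)$ |
| $R_\to$ | $h(a)\to h(b)=h(b)$ |
| $R_*$ | $h(a)=\{\varnothing\}$, $\ Y\in h(b)$, $\ Y\notin h(c)$ |

We now code a system by a diagram in which the implications within each triple are trivial. Four extra vertices make this possible.

Fix $\Sigma$ with goal $\psi$, and put $D=\{1,2,3,4\}$. Let $\Lambda$ be the finite lattice of polynomials in the variables of $\Sigma$, up to equivalence, with $\mathbf F$ adjoined below $\bot$. Let $P$ be the lattice of order-reversing maps $a:\mathcal P(D)\to\Lambda$ with $a(\varnothing)\ne\mathbf F$. Read as a table of sections, each $a\in P$ defines a nonempty downset of $\mathcal P(D)\times N$, for any model $N$.

Identify polynomials with constant maps, and define
$$u_i(d)=\begin{cases}\top&i\notin d\\ \mathbf F&i\in d,\end{cases}\qquad o_i(d)=\begin{cases}\bot&d\subseteq\{i\}\\ \mathbf F&\text{otherwise,}\end{cases}\qquad\hat\psi=\psi\vee u_1\vee\dots\vee u_4.$$
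The least element of $P$ is $o=u_i\wedge o_i=\bot\wedge u_1\wedge\dots\wedge u_4$. It defines $\{(\varnothing,0)\}$.

For $\kappa=[a,b,c]\in\Sigma$ put
$$\kappa^-=a\wedge(c\vee u_1),\qquad\kappa^+=b\vee c\vee u_1.$$
Then $\kappa^-\le\kappa^+$, and:

**(4)** If $z$ is correct for $\kappa$ and $(d,z)\notin\kappa^-$, some point below $(d,z)$ lies in $\kappa^+\setminus\kappa^-$.

Indeed, if $z\nVdash a$, take $(\varnothing,z)$. Otherwise $1\in d$ and $z\nVdash c$, and we take $(d,z')$ for a witness $z'$.

Write $a\lhd b$ if $(a,b)=(\kappa^+,\kappa^-)$ for some $\kappa\in\Sigma$, or if $a\to b=b$ in $\mathcal P(D)\times N$ for every $N$. This relation is decidable, by (2) and the decidability of intuitionistic logic. If $a\lhd b$ and $N$ satisfies $\Sigma$, then $a\to b=b$ in $\mathcal P(D)\times N$.

Say that $b$ *ignores* $i$ if $b(d)=b(d\setminus\{i\})$ for all $d$. Deleting $i$ from a point shows:

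**(5)** If $b$ ignores $i$ and $u_i\le a$, then $a\lhd b$.

Call $(a,b)$ *tame* if ($a\le b$ or $a\lhd b$) and ($b\le a$ or $b\lhd a$). The diagram $G(\Sigma)$ has universe $P$, the diagonal $R_=$, and
$$\begin{aligned}R_\wedge&=\{(a,b,a\wedge b):(a,b)\text{ tame}\},&R_\vee&=\{(a,b,a\vee b):(a,b)\text{ tame}\},\\R_\to&=\{(a,b,b):(a,b)\text{ tame},\ a\lhd b\},&R_*&=\{(o,\top,\hat\psi)\}.\end{aligned}$$
It is computable from $\Sigma$.

**Lemma 6.** A closed class containing a realization of $G(\Sigma)$ contains a refutation of $\Sigma$.

*Proof.* Let $h$ be a realization on $Y$.

*Step 1.* We have $u_i\lhd o_i$ by (5), and $o_i\lhd u_i$ by considering the point $(\{i\},0)$. Hence $h(o_i)\cap h(u_i)=\{\varnothing\}$ and $h(o_i)\to h(u_i)=h(u_i)$. Put $Y_i=\bigcup h(o_i)$, which is a team by (C1). The two equations give
$$h(u_i)=\{Z:Z\cap Y_i=\varnothing\}.$$

*Step 2.* Suppose $a$ ignores $i$. Then $u_i\lhd a$ by (5), and $a\lhd u_i$ because $(\{i\},0)\in a$. So $h$ preserves $a\wedge u_i$ and $a\vee u_i$, and
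$$Z\in h(a)\iff Z\setminus Y_i\in h(a).\tag{6}$$
In particular $h(\hat\psi)=h(\psi)\cup\bigcup_ih(u_i)$. Thus $Y\notin h(\psi)$, and every $Y_i$ is nonempty.

*Step 3.* Suppose $a\le b$ and both ignore $4$. The pair $(a,b\vee u_4)$ is tame by (5), and its meet is $a$. So $h(a)\subseteq h(b)\cup h(u_4)$. Evaluating at $Z\cup Y_4$ and using (6) gives $h(a)\subseteq h(b)$.

*Step 4.* Suppose $a,b$ ignore $2,3,4$, and let $\circ$ be $\wedge$ or $\vee$. The pair $(a\vee u_2,b\vee u_3)$ is tame by (5), and
$$a\circ b\le(a\vee u_2)\circ(b\vee u_3)\le(a\circ b)\vee u_2\vee u_3.$$
By Steps 2 and 3, $h(a\circ b)$ and $h(a)\circ h(b)$ agree on teams containing $Y_2\cup Y_3$. By (6), they agree everywhere.

*Step 5.* Put $Y_0=Y\setminus\bigcup_iY_i$, and give each variable $p$ of $\Sigma$ the value $h(p)$ restricted to $Y_0$. This model is in the class by (C2). Since $o=\bot\wedge\bigwedge_iu_i$, Step 2 shows that $h(\bot)$ restricts to $\{\varnothing\}$. By Step 4, every polynomial $a$ has as its value the restriction of $h(a)$. By (6), $Y_0$ refutes $\psi$.

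Let $\kappa=[a,b,c]\in\Sigma$, and let $Z\subseteq Y_0$ lie in $h(a)\setminus h(c)$. Then $Z\cup Y_1$ lies in $h(a)$ but not in $h(\kappa^-)=h(a)\cap(h(c)\cup h(u_1))$. So it has a subteam $Z'\in h(\kappa^+)\setminus h(\kappa^-)$. Since $Z'\in h(a)$, we get $Z'\notin h(c)\cup h(u_1)$, and hence $Z'\in h(b)$. By (6), $Z'\setminus Y_1$ is a witness for $Z$. ∎

## 5. The interpreter

Let $\Theta$ be a relational sentence whose vocabulary includes the five symbols $R_\tau$. Say that $\Theta$ *describes* a diagram $G$ if:

- $\Theta$ has a finite model containing the universe of $G$, in which the five relations are exactly those of $G$; and
- $G$ maps homomorphically into every model of $\Theta$.

We define a system $\Sigma(\Theta)$, computable from $\Theta$ alone. Use the notation of Section 3, and write $r_\tau$ for the variable of $R_\tau$ on sorts $1,2,3$. The *context formulas* are $\varphi_\Theta$, $\psi_\Theta$,
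$$n=\bigwedge_ln_l,\quad n^i=\bigwedge_{l\ne i}n_l\ \ (i\le3),\quad\varepsilon=\neg n,\quad\nu_3=n_1\vee n_2\vee n_3,\quad\rho_\tau=\varepsilon\to r_\tau,$$
and their subformulas.

Name each context formula by a *context variable*, with variables naming themselves. Clauses can define these names. Lattice operations use equations, and $p\leftrightarrow(a\to b)$ is equivalent to the three clauses $p\wedge a\le b$, $b\le p$ and $[\top,a,p]$. Inside clauses, we write context formulas for their names.

Take further variables $x_1,x_2,x_3,g,m,q$, and define sets of clauses:
$$\begin{gathered}\Gamma_=:\ x_1=x_2=x_3;\qquad\Gamma_\wedge:\ x_3=x_1\wedge x_2;\qquad\Gamma_\vee:\ x_3=x_1\vee x_2;\\\Gamma_\to:\ [\top,x_1,x_2];\qquad\Gamma_*:\ x_1\le\varepsilon,\ \ \top\le x_2,\ \ x_3\le m.\end{gathered}$$
The system $\Sigma(\Theta)$ has goal $\psi_\Theta\vee q$ and the following clauses, for all $\tau$ and all $i\le3$:

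- **(I0)** the definitions of the context variables, and $\top\le\varphi_\Theta$;
- **(I1)** $[\rho_\tau,n^i,x_i]$, $\ [\rho_\tau,n,g]$, $\ [\rho_*,n,m]$, and $\rho_\tau\wedge\varepsilon\le x_i$;
- **(I2)** $[\rho_\tau\wedge g\wedge a,\ b,\ c\vee\nu_3]$ for each $[a,b,c]\in\Gamma_\tau$;
- **(I3)** $m\le q$ and $[\top,\rho_*\wedge g,q]$.

**Lemma 7.** If $\Theta$ describes $G$, then a closed class containing a refutation of $\Sigma(\Theta)$ contains a realization of $G$.

*Proof.* By Lemmas 3(b) and 2(b), the refutation contains teams $A_i$ representing a model of $\Theta$. Map $G$ homomorphically into that model. For $a\in G$ and $i\le3$, choose $a^i\in A_i$ representing the image of $a$.

Since $q$ fails, (I3) gives a team satisfying $\rho_*\wedge g$ and refuting $m$. By (I1), it has a subteam $Y$ satisfying $n\wedge g$ and refuting $m$. This $Y$ is disjoint from all the $A_i$. Put
$$h_i(a)=\{Z\subseteq Y:\{a^i\}\cup Z\Vdash x_i\}.$$

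Let $(a_1,a_2,a_3)\in R_\tau$, let $t=\{a_1^1,a_2^2,a_3^3\}$, and let $Z\subseteq Y$. The subteams of $t\cup Z$ satisfying $\varepsilon$ are exactly the subsets of $t$. Since $t\Vdash r_\tau$, we have $t\cup Z\Vdash\rho_\tau$. Now (I1) gives
$$t\cup Z\Vdash g,\qquad t\cup Z\Vdash x_i\iff Z\in h_i(a_i),\qquad\varnothing\in h_i(a_i).$$

The subteams of $t\cup Y$ refuting $\nu_3$ are exactly those of the form $t\cup Z$. So (I2) imposes $\Gamma_\tau$ on these teams. For $R_=$ it gives $h_1=h_2=h_3=:h$. For the other relations it gives the requirements on a realization, where for $R_*$ we use $t\cup Y\nVdash m$. By (C2), this realization belongs to the class. ∎

### The intended models

Suppose $\Theta$ describes $G(\Sigma')$, where $\Sigma'$ has goal $\psi'$. Fix a finite model $\mathfrak A$ as in the definition of "describes", and let $C=\bigsqcup_iA_i$ be given by Lemma 2(a). Regard a triple $(a_1,a_2,a_3)$ as the set $\{(a_1,1),(a_2,2),(a_3,3)\}\subseteq C$. A *face* is a subset of a triple in some $R_\tau$. Let $t_*$ be the triple of $R_*$.

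Let $N$ be any model, and let $\eta$ be either $\top$ or $\bigwedge\Sigma'$. We define a valuation on $\mathcal P(C)\times(\mathcal P(D)\times N)$.

Interpret the context variables according to Lemma 3(a). By (2), their sections at $w\subseteq C$ lie in $\{\mathbf F,o,\top\}$ and do not depend on $N$. In particular, $\rho_\tau$ holds iff $w$ is contained in a triple of $R_\tau$, and every section of $\varepsilon$ is $o$. The other variables have these sections:

| Variable | Section at $w\subseteq C$ |
|---|---|
| $x_i$ | $a$ if $w$ is a face containing $(a,i)$; $\top$ if $w$ is a face missing $A_i$; otherwise $\mathbf F$ |
| $g$ | $\eta$ if $w$ is a face; otherwise $\mathbf F$ |
| $m$ | $\hat\psi'$ if $w\subseteq t_*$; otherwise $\mathbf F$ |
| $q$ | $(\eta\to\psi')\vee u_1\vee\dots\vee u_4$ if $w\supseteq t_*$; otherwise $\top$ |

The formulas $\eta$ and $\eta\to\psi'$ are evaluated in the coordinate $N$.

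For $\eta=\top$, call this model $S(N)$, and read $\top\to\psi'$ as $\psi'$. The sections of its variables at subsets of $C\sqcup D$ are polynomials or $\mathbf F$. For $\eta=\bigwedge\Sigma'$, call it the *guarded* model $S^\circ(N)$. If $N$ satisfies $\Sigma'$, then $S(N)=S^\circ(N)$.

**Lemma 8.** (a) $S^\circ(N)$ satisfies $\Sigma(\Theta)$ for every $N$.

(b) In $S(N)$, a point $(w,d,z)$ is correct for all clauses of $\Sigma(\Theta)$ if $w$ is not a face, or if $z$ is correct for all clauses of $\Sigma'$.

*Proof.* We treat both models together. Lemma 3(a) gives (I0). In (I1), witnesses are obtained by replacing $w$ with $w\cap A_i$ or with $\varnothing$. The last clause of (I1) holds because every element of $P$ contains $(\varnothing,0)$.

The table gives $m\le q$. If $q$ fails at $(w,d,z)$, then $w\supseteq t_*$, $d=D$, and some $z'\le z$ satisfies $\eta$ and refutes $\psi'$. Then $(t_*,D,z')$ is a witness for (I3).

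For (I2), only points satisfying $\rho_\tau\wedge g$ and refuting $\nu_3$ matter. At such a point, $w$ is a triple $(a_1,a_2,a_3)\in R_\tau$ and $x_i$ has section $a_i$. All equations and inequalities in $\Gamma_\tau$ then hold by the definition of $G(\Sigma')$.

For $R_\to$ we have $a_1\lhd a_2$. This supplies a witness with the same $w$, unconditionally unless $(a_1,a_2)=(\kappa^+,\kappa^-)$. In that case (4) supplies one if $z$ is correct for $\kappa$. In (a) this follows from $g$, and in (b) it is assumed. ∎

**Lemma 9 (depth reduction).** Suppose $\Theta$ describes $G(\Sigma')$, where $\Sigma'=\Sigma(\Theta')$, and $\Theta'$ describes $G(\Sigma'')$. Let $S,S'$ be the corresponding constructions, and let $\chi$ have positive depth. Then each section of $\chi$ in $S(S'(N))$, taken over all the finite coordinates, is equivalent on all models $N$ of $\Sigma''$ to $\mathbf F$ or to a formula of smaller depth. This formula is computable and independent of $N$.

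*Proof.* First consider $S(M)$, where $M$ satisfies $\Sigma'$. Let $\alpha,\beta$ be polynomials.

*Claim 1. Each section $(\alpha\to\beta)_{(w,d)}$ is $\mathbf F$ or a lattice combination of polynomials and negated polynomials.*

Fix $v\subseteq C$. There is a tame pair $(a,b)$ such that the sections at $v$ of all variables lie in
$$H=\{\mathbf F,\ o,\ a\wedge b,\ a,\ b,\ a\vee b,\ \top\}.$$
If $v\subseteq t_*$ or $v$ is not a face, take $a=b=\hat\psi'$. Otherwise $m_v=\mathbf F$ and $q_v=\top$, and we take the first two entries of a triple in some $R_\tau$ containing $v$.

So $\alpha_v,\beta_v\in H$. Tameness gives $a\to b\in\{b,\top\}$ and $b\to a\in\{a,\top\}$. It follows that an implication between members of $H$ lies in $H$ or has the form $c\to o$ with $c\in P$. By (2), the section of $c\to o$ at $d$ is $\mathbf F$ or $\neg c(\varnothing)$. Taking the conjunction over $v\subseteq w$ proves the claim.

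*Claim 2. Each section $(\neg\alpha)_{(w,d)}$ is $\mathbf F$, $\bot$ or $\top$.*

By (2), $(\neg\alpha)_w$ is $\mathbf F$ or $\alpha_\varnothing\to o$. Here $\alpha_\varnothing\in\{o,\hat\psi',\top\}$. Every nonzero point of $\mathcal P(D)\times M$ lies above a nonzero point $(\{i\},0)$ or $(\varnothing,z)$, and both kinds belong to $\hat\psi'$. Thus $\hat\psi'\to o=o$. Hence $(\neg\alpha)_w\in\{\mathbf F,o,\top\}$, which proves the claim.

Apply Claim 1 with $M=S'(N)$, which satisfies $\Sigma'$ by Lemma 8. Then apply Claim 2 to $S'$. This shows that formulas of depth one have sections that are polynomials or $\mathbf F$.

In general, $\chi$ arises from a formula of smaller depth by substituting formulas of depth at most one. The rules (2) do not increase depth, so the lemma follows. Every step is effective and independent of $N$. ∎

## 6. Towers give Friedman logics

A *tower* is a sequence $\Theta_0,\Theta_1,\dots$ in which $\Theta_j$ describes $G(\Sigma_{j+1})$, where $\Sigma_j=\Sigma(\Theta_j)$. Fix the finite models involved. Let $S_j,S_j^\circ$ be the corresponding constructions, and let $K_j=C_j\sqcup D$ be their finite vertex sets. Put $X_j=\bigsqcup_{l\ge j}K_l$.

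**Lemma 10.** There are team models $\Omega_j$, whose teams are the finite and cofinite subsets of $X_j$, such that $\Omega_j=S_j(\Omega_{j+1})$ and $\Omega_j$ is a refutation of $\Sigma_j$. The variables true at $X_j$ are exactly those whose section at $K_j$ is $\top$.

*Proof.* The *length* of a team $Z\subseteq X_j$ is the least $\ell$ such that $Z\cap X_{j+\ell}$ is $\varnothing$ or $X_{j+\ell}$. Make all variables true at $\varnothing$, and define their values at $X_j$ as stated. For teams of positive length, define recursively
$$Z\Vdash p\iff Z\cap X_{j+1}\Vdash p_{Z\cap K_j}.$$
This is legitimate because the sections are polynomials or $\mathbf F$, and so are evaluated pointwise.

The equivalence also holds for length zero. This is clear for $\varnothing$. At $K_j$, all variables have section $\top$ or $\mathbf F$, except $q$, whose section is the goal of $\Sigma_{j+1}$. Both $q$ and the name of $\psi_{\Theta_j}$ are declared false at $X_j$. So every goal is false at the greatest team, and the equivalence holds there too.

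Induction on length, simultaneously for all $j$, shows that the values are downsets.

It remains to see that every team is correct for $\Sigma_j$. The empty team is. So is $X_j$, by Lemma 8(b), because $C_j$ is not a face. For teams of positive length, use induction and Lemma 8(b). ∎

For any model $N$, put
$$U_{j,\ell}(N)=S_jS_{j+1}\cdots S_{j+\ell-1}S^\circ_{j+\ell}(N).$$
By Lemma 10, $U_{j,\ell}(\Omega_{j+\ell+1})=\Omega_j$.

**Lemma 11.** (a) Whether $\chi$ holds in $\Omega_j$ can be decided from finitely many levels of the tower.

(b) If $\chi$ holds in $\Omega_j$ and $\ell\ge2\,\mathrm{depth}(\chi)$, then $\chi$ holds in $U_{j,\ell}(N)$ for every $N$.

*Proof.* Take $\ell\ge2\,\mathrm{depth}(\chi)$ and apply Lemma 9 repeatedly. The section of $\chi$ at $K_j\sqcup\dots\sqcup K_{j+\ell-1}$ is equivalent, on all models of $\Sigma_{j+\ell}$, to a computable $a$ that is a polynomial or $\mathbf F$. So $\chi$ holds in $\Omega_j$ iff $X_{j+\ell}\Vdash a$. Lemma 10 decides this, proving (a).

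The variables true at $X_{j+\ell}$ are context variables all of whose sections are $\top$. They therefore hold throughout $S^\circ_{j+\ell}(N)$. Hence, if $X_{j+\ell}\Vdash a$, then $a$ holds throughout $S^\circ_{j+\ell}(N)$. That model satisfies $\Sigma_{j+\ell}$ by Lemma 8(a), so (b) follows. ∎

Let $\mathcal T$ be a set of towers. Let $\mathcal C(\mathcal T)$ consist, up to isomorphism, of the finite products of one-vertex factors and models $\Omega_j$ from towers in $\mathcal T$, with arbitrary decomposable valuations. Let $L(\mathcal T)$ be the set of formulas true in all these models. Note that $L(\varnothing)=\mathrm{ML}$.

**Theorem 12.** The class $\mathcal C(\mathcal T)$ is closed, and $L(\mathcal T)$ is a Friedman logic.

*Proof.* *Closure.* In $S_j$, the section of every variable at the empty subset of $K_j$ is $\bot$ or $\top$. So all singletons in $X_j\setminus K_j$ satisfy the same formulas in $\Omega_j$. The union of a decomposable set of teams is therefore finite or cofinite in each factor. This gives (C1).

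Unfolding a factor $\Omega_j$ as $\mathcal P(K_j)\times\Omega_{j+1}$ preserves decomposability. Given the data of (C2), unfold until $Y$ is a union of factors and each $t_p$ consists of one-vertex factors. Fixing the coordinates outside $Y$ turns a decomposable set into a decomposable or empty set. The empty case is excluded by $t_p\Vdash\chi_p$. This gives (C2).

*Logic and disjunction property.* All formulas have decomposable values, so $L(\mathcal T)$ is closed under substitution. It is therefore an intermediate logic. Given countermodels to $\alpha$ and $\beta$, their product under $p\mapsto p^{(1)}\cap p^{(2)}$ belongs to the class. It contains both countermodels as downsets, so its greatest team refutes $\alpha\vee\beta$.

*Structural completeness.* Suppose $\alpha\to\beta\notin L(\mathcal T)$. By (C2), the class contains a model
$$B=\mathcal P(K)\times\Omega^1\times\dots\times\Omega^r$$
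whose greatest team satisfies $\alpha$ but not $\beta$. Here each $\Omega^i$ is a level of some tower in $\mathcal T$. The value of $\alpha$ is a lattice expression in finitely many sets $\chi^{(i)}$ and sets depending only on $\mathcal P(K)$. Choose $\ell$ at least twice the depth of every such $\chi$.

Replace each $\Omega^i$ by the corresponding $U_{j,\ell}(N_i)$, where $N_i$ is an arbitrary team model, and keep the expressions defining the valuation. By Lemma 11(b), each of the formulas $\chi$ that was true in its factor remains true. The expression for $\alpha$ is monotone and independent of the factors, so $\alpha$ remains true.

The new model has the form $\mathcal P(K')\times N_1\times\dots\times N_r$, with a valuation given by expressions independent of the $N_i$. Let $\sigma$ be its substitution from Lemma 1. Part (a) of that lemma gives $\sigma\alpha\in L(\mathcal T)$.

Taking each $N_i$ to be the appropriate $\Omega_{j+\ell+1}$ recovers $B$. So part (b) gives $\sigma\beta\notin L(\mathcal T)$. Thus $\alpha/\beta$ is not admissible. ∎

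## 7. Proof of Theorem A

Consider counter machines that start with all counters zero and have additional instructions "print the first three counters as a triple of $R_\tau$".

**Lemma 13.** From such a machine $M$ one can compute a sentence $\Theta_M$ such that, if $M$ halts having printed a diagram $G$, then $\Theta_M$ describes $G$.

*Proof.* Use the symbols $R_\tau$, Zero, Succ, and a symbol $Q_s$ for each state. Take the axiom $\exists v\,(\mathrm{Zero}(v)\wedge Q_{\rm start}(v,\dots,v))$, and the universal closures of the following.

- For an increment of counter $i$: $\ Q_s(\bar v)\to\exists w\,\mathrm{Succ}(v_i,w)$ and $Q_s(\bar v)\wedge\mathrm{Succ}(v_i,w)\to Q_{s'}(\bar v[w/v_i])$.
- For a test with decrement: $\ Q_s(\bar v)\wedge\mathrm{Zero}(v_i)\to Q_{s'}(\bar v)$ and $Q_s(\bar v)\wedge\mathrm{Succ}(w,v_i)\to Q_{s''}(\bar v[w/v_i])$.
- For printing: $\ Q_s(\bar v)\to R_\tau(v_1,v_2,v_3)\wedge Q_{s'}(\bar v)$.

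The numbers reached, the configurations visited and the triples printed form the required finite model. In any model, choose images of $0,1,2,\dots$ as these numbers are first reached. Induction along the run shows that all configurations and printed triples are preserved. ∎

We now use a Rosser-style diagonalization. By the recursion theorem, we may define machines $M(e,j)$, for $e,j\in\mathbb N$, that have access to the whole family. Put
$$\Theta^e_j=\Theta_{M(e,j)},\qquad T^e=(\Theta^e_j)_{j\in\mathbb N}.$$
Let $\delta_e$ be the implication from $\bigwedge\Sigma(\Theta^e_0)$ to the goal of that system.

Define a single *search*. It dovetails over all $e$ and all finite descriptions of models in $\mathcal C(\{T^{e'}:e'\ne e\})$. A description lists the factors and gives expressions for the variables of $\delta_e$. For each description, the search runs the algorithm given by (1) and Lemma 11(a), obtaining the finite models by running the machines. If the sequences used are towers, this algorithm terminates and correctly decides whether $\delta_e$ fails. At the first reported failure, the search stops and returns $e$.

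The machine $M(e,j)$ runs the search for $j$ steps.

- If the search has returned $e$, it prints the one-element diagram $G_0$ with all five relations full.
- Otherwise it prints $G(\Sigma(\Theta^e_{j+1}))$.

Every $M(e,j)$ halts. The diagram $G_0$ has no realization, because $R_*$ would require both $Y\in h(a)$ and $Y\notin h(a)$.

Suppose the search returns $e$. Then every $T^{e'}$ with $e'\ne e$ is a tower, so the reported failure is correct. The closed class $\mathcal C(\{T^{e'}:e'\ne e\})$ therefore contains a refutation of $\Sigma(\Theta^e_0)$. Let $j$ be least such that $M(e,j)$ prints $G_0$. Applying Lemmas 7 and 6 a total of $j$ times gives a refutation of $\Sigma(\Theta^e_j)$. Lemma 7 then gives a realization of $G_0$, a contradiction.

So the search never returns. Consequently every $T^e$ is a tower, every test terminates correctly, and
$$\delta_e\in L(\{T^{e'}:e'\ne e\}).$$
On the other hand, $\delta_e$ fails in the model $\Omega_0$ of $T^e$, by Lemma 10.

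Put $L_I=L(\{T^e:e\in I\})$. By Theorem 12 this is a Friedman logic. We have $L_\varnothing=\mathrm{ML}$, and $\delta_e\in L_I$ iff $e\notin I$. ∎

## 8. Friedman's Problem 42

Problem 42 asks for a Boolean valuation of the modal formulas under which all variables are true, and $\Box\alpha$ is true iff every substitution instance of $\alpha$ is true. Prucnal [12] obtained one from his solution of Problem 41. We make the corresponding passage for our logics.

**Corollary 14.** There are $2^{\aleph_0}$ such valuations.

*Proof.* Let $L=L(\mathcal T)$. Evaluate modal formulas on the nonempty teams of the products in $\mathcal C(\mathcal T)$. Here $\Box$ ranges over nonempty subteams, and variables denote Boolean combinations of decomposable sets. By (1), such combinations are closed under $\Box$. So the set $L^\Box$ of valid formulas is closed under substitution, and it contains S4.

Let $V$ be the Boolean valuation that makes all variables true, and makes $\Box\alpha$ true iff $\alpha\in L^\Box$.

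First, $V$ satisfies every $\alpha\in L^\Box$. To see this, take a countermodel for each invalid $\beta$ such that $\Box\beta$ is a subformula of $\alpha$. Form their product with one extra vertex. Keep the given valuations on teams inside the individual countermodels, and make all variables true elsewhere. The greatest team agrees with $V$ on all subformulas of $\alpha$, so $V$ satisfies $\alpha$. It follows that if $V$ satisfies $\Box\alpha$, it satisfies every instance of $\alpha$.

Let $\chi^\Box$ be the Gödel translation of $\chi$. Since S4 proves $\chi^\Box\leftrightarrow\Box\chi^\Box$, the valuation $V$ satisfies $\chi^\Box$ iff $\chi\in L$. In particular, $V$ determines $L$.

Now suppose $\alpha\notin L^\Box$. After restriction, $\alpha$ fails at the greatest team of a model. Name the decomposable sets in its valuation by intuitionistic variables. This gives an instance of $\alpha$, false at that team, which is S4-equivalent to a Boolean combination of translations $\chi_1^\Box,\dots,\chi_s^\Box$.

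Apply structural completeness to the implication from the conjunction of the true $\chi_i$ to the disjunction of the false ones. We obtain $\sigma$ such that $\sigma\chi_i\in L$ exactly for the true $\chi_i$. Substituting $(\sigma p)^\Box$ for each $p$ gives an instance of $\alpha$ that is false under $V$.

So $V$ solves Problem 42, and Theorem A supplies continuum many distinct such valuations. ∎
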